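\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cb}{\mathsf{c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Optimal sweepouts by complex hypersurfaces}
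\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many parameters can a family of almost area-minimizing cycles have? We determine the asymptotic answer for integral cycles of codimension two on a projective manifold, counting parameters by cup powers, as in the definition of the volume spectrum.

The answer is the Riemann--Roch number. For a line bundle $L$ on a compact K\"ahler manifold of dimension $n$, the min--max widths of the class of $kL$ are asymptotic to the calibration bound up to $\vol(L)k^n/n!$ parameters, and exceed it by a definite factor afterwards. Complete linear systems are therefore asymptotically the largest almost minimizing families, and the volume of a line bundle is given by a Riemannian min--max formula.

On an almost K\"ahler manifold of real dimension $2n\geq6$ we find a dichotomy: almost calibrated families with a positive multiple of $k^n$ parameters exist only if the almost complex structure is integrable. In particular, Donaldson's hypersurfaces fit into almost calibrated families of Riemann--Roch size only on K\"ahler manifolds.

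Both results come from one construction, which extracts from a large sweepout a closed positive current whose Monge--Amp\`ere density dominates a prescribed volume form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How many parameters can a family of almost area-minimizing cycles have? On a projective manifold, all divisors of a complete linear system minimize area in their homology class, and they form a projective space whose dimension is governed by the Riemann--Roch theorem. We show that a small allowance of area does not buy a substantially larger family, even when arbitrary integral currents are admitted.

Since any cycle can be perturbed in infinitely many directions, parameters have to be counted topologically. The \emph{volume spectrum} does this. The space of cycles of a closed manifold carries a distinguished cohomology class, which detects the families that sweep out the manifold \cite{Almgren}. A family on which the $p$-th power of this class is nonzero is a \emph{$p$-sweepout}, and the least possible maximal area of a $p$-sweepout is the \emph{$p$-width}. M.~Gromov \cite{Gromov88,Gromov03} and L.~Guth \cite{Guth} found the order of growth of the widths of cycles modulo two, and Weyl laws were proved in \cite{LMN,GL}; see \cite{Gromov17} for the surrounding program.

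Algebraic hypersurfaces are the basic examples. Guth showed that real hypersurfaces in codimension one, and complex hypersurfaces in codimension two, give the correct order of growth. He asked whether families of real algebraic cycles realize the widths themselves \cite[Introduction]{Guth}. On the round two-sphere they do, by a theorem of O.~Chodosh and C.~Mantoulidis \cite{CM}.

We study the complex counterpart of Guth's question in all dimensions, for integral cycles of codimension two in a fixed homology class. (The first width of an integral class of codimension one is studied in \cite{Nguyen}.) A linear system is automatically optimal for its own number of parameters. The problem is to decide whether non-algebraic cycles can do better, by reaching substantially more parameters with essentially the same area. We have not found this form of the question stated in print.

\subsection{Sweepouts by algebraic hypersurfaces}

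Throughout, $(X,\omega,J)$ is a closed connected almost K\"ahler manifold of real dimension $2n$, with metric $\omega(\cdot,J\cdot)$. A \emph{cycle} is an integral cycle of real codimension two. We write $\M(T)$ for its mass and $[T]\in H^2(X,\R)$ for its dual class, and we denote by $\cZ(\alpha,M)$ the compact space of cycles of class $\alpha$ and mass at most $M$. The distinguished class $\lambda$ has degree two; it is constructed in Section \ref{sec:index}. The widths of the class $\alpha$ are
\[
w_p(\alpha):=\inf\{M\mid \lambda^p\neq0\text{ on }\cZ(\alpha,M)\},\qquad p=0,1,2,\dots
\]
Wirtinger's inequality gives, for every $p$, the \emph{calibration bound}
\begin{equation}\label{eq:calibration}
w_p(\alpha)\geq\cb(\alpha):=\frac1{(n-1)!}\int_X\alpha\wedge\omega^{n-1}.
\end{equation}

\subsubsection{Points on the projective line}
The case $X=\CP^1$ shows what to expect. A cycle of degree $d\geq1$ is a finite sum of signed points, and its mass is at least $d$. The zero sets of binary forms of degree $d$ form a $d$-sweepout, so $w_p(d)=d$ for $p\leq d$.

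Conversely, fix $M+1$ disjoint discs. A cycle of mass at most $M$ misses one of them, and $\lambda$ vanishes on the set of cycles that miss a given disc. By the Lusternik--Schnirelmann principle, $\lambda^{M+1}=0$ on the cycles of mass at most $M$. Hence $w_p(d)\geq p$, and the widths leave the calibration bound precisely when the polynomials run out.

From now on $n\geq2$. The same argument, spending one power of $\lambda$ on each ball of a packing, is the one used by Gromov and Guth. It gives $w_p\geq cp^{1/n}$ with a constant that is not sharp. On $\CP^n$ this improves on \eqref{eq:calibration} only when $p$ is a sufficiently large multiple of $d^n$.

\subsubsection{Hypersurfaces of the projective space}
Our first result locates the transition. We write $w_p(d)$ for the widths of $d$ times the hyperplane class in the Fubini--Study metric.

\begin{theorem}[The largest almost minimizing families]\label{thm:CPn}
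For every $n\geq2$ and $\delta>0$ there is $c>0$ such that, for all $d\geq1$,
\begin{align*}
w_p(d)&=d\cdot\vol(\CP^{n-1})&&\text{if }\ p<\tbinom{n+d}{n},\\
w_p(d)&\geq(1+c)\,d\cdot\vol(\CP^{n-1})&&\text{if }\ p\geq(1+\delta)\tbinom{n+d}{n}.
\end{align*}
\end{theorem}

The first line is elementary, and for a fixed degree the second follows by compactness. The content of the theorem is that $c$ does not depend on $d$. The permitted excess of area then grows linearly in $d$, so that a competitor need not lie near any particular algebraic hypersurface at the scale of its sheets.

\subsection{A min--max formula for the volume of a line bundle}

To state the general result we give a name to the transition point.

\begin{definition}[The threshold of a class]\label{def:tau}
Let $a\in H^2(X,\R)$. A number $t>0$ is \emph{attained at $a$} if there are real numbers $k_j\to\infty$, integral classes $\alpha_j$ and integers $p_j$ with
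\[
\frac{\alpha_j}{k_j}\to a,\qquad \frac{w_{p_j}(\alpha_j)}{k_j}\to\cb(a),\qquad \liminf_{j\to\infty}\frac{n!\,p_j}{k_j^n}\geq t.
\]
The \emph{threshold} $\tau(a)$ is the supremum of these numbers, and is zero if there are none.
\end{definition}

Recall that the volume of a holomorphic line bundle is
\[
\vol(L)=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^0(X,kL).
\]
S.~Boucksom \cite{Boucksom} extended it to all pseudoeffective $(1,1)$-classes of a compact K\"ahler manifold. We set $\vol(a)=0$ for the other classes in $H^2(X,\R)$.

\begin{theorem}[Threshold and volume]\label{thm:volume}
Let $X$ be K\"ahler. Then $\tau(a)\leq\vol(a)$ for every $a\in H^2(X,\R)$, with equality if $a$ is a real combination of first Chern classes of holomorphic line bundles.

Moreover, let $a=c_1(L)$ with $L$ holomorphic, and let $n!\,p_k/k^n\to t\in(0,\infty)$. Then
\[
\lim_{k\to\infty}\frac{w_{p_k}(ka)}k=\cb(a)\ \text{ if }t\leq\vol(L),\qquad
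\liminf_{k\to\infty}\frac{w_{p_k}(ka)}k>\cb(a)\ \text{ if }t>\vol(L).
\]
\end{theorem}

The widths depend only on the oriented Riemannian manifold $X$, so they determine the volume of every line bundle. An algebraic relative of this statement is B.~Lehmann's description of the volume by the number of general points through which a divisor can pass \cite{Lehmann}. That count is of no use for integral currents, which can reach any finite set at an arbitrarily small cost in area.

Letting the class vary, we obtain the sharp constant in Weyl's inequality for almost calibrated sweepouts.

\begin{corollary}[A sharp Weyl inequality]\label{cor:weyl}
Let $X$ be almost K\"ahler, of Riemannian volume $V$. If $p_j\to\infty$ and $w_{p_j}(\alpha_j)=(1+o(1))\,\cb(\alpha_j)$, then
\[
w_{p_j}(\alpha_j)\geq(n-o(1))\,V^{\frac{n-1}n}\,p_j^{\frac1n}.
\]
The constant $n$ is attained whenever $X$ is K\"ahler and $[\omega]$ is integral.
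\end{corollary}

\subsection{A min--max criterion for integrability}

Suppose that $[\omega]$ is integral, but that $J$ is not necessarily integrable. S.~Donaldson \cite{Donaldson} constructed symplectic hypersurfaces in the class $k[\omega]$ whose tangent spaces become complex as $k\to\infty$. Thus $w_0(k[\omega])/k\to\cb([\omega])$. There are also spaces of almost holomorphic sections whose dimension is the Riemann--Roch number \cite{BU,SZ}. One might expect a parametric version of Donaldson's theorem, producing almost calibrated sweepouts of comparable size. This is impossible, by any construction.

\begin{theorem}[Large almost calibrated sweepouts force integrability]\label{thm:integrable}
Let $n\geq3$. If $J$ is not integrable, then $\tau(a)=0$ for every $a\in H^2(X,\R)$.

In particular, suppose that $[\omega]$ is integral and that $n!\,p_k/k^n\to t$ with $0<t\leq\int_X\omega^n$. Then $X$ is K\"ahler if and only if
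\[
\lim_{k\to\infty}\frac{w_{p_k}(k[\omega])}{k}=\cb([\omega]).
\]
\end{theorem}

It is enough for the Nijenhuis tensor to be nonzero at one point. So the threshold of $[\omega]$ drops from $\int_X\omega^n$ to zero under an arbitrarily small non-integrable perturbation of $J$.

\subsection{From sweepouts to Monge--Amp\`ere inequalities}

All the upper bounds on $\tau$ follow from the next result. We denote by $\cC(a)$ the set of closed positive $(1,1)$-currents in the class $a$, and by $S_\ac$ the absolutely continuous part of $S$.

\begin{theorem}[Prescribing the Monge--Amp\`ere density]\label{thm:MA}
Let $X$ be almost K\"ahler and let $\mu$ be a smooth positive volume form with $\int_X\mu<\tau(a)$. Then there is $S\in\cC(a)$ such that $S_\ac^n\geq\mu$ almost everywhere.
\end{theorem}

The proof spends many powers of $\lambda$ on each ball instead of one. A holomorphic function on a ball can be made to vanish to order $m$ at the center by about $m^n/n!$ linear conditions, and its zero set then has at least $m$ times the area of a hyperplane. We show that this count survives for almost holomorphic integral currents, once the linear conditions are replaced by powers of $\lambda$. We apply it in balls of radius comparable to $k^{-1/2}$ which almost fill $X$. These balls may be taken round for any Hermitian metric, and a minimax argument over the metrics turns the resulting bounds on traces into a bound on the determinant.

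Several ingredients have a history. The localization of cup powers is due to Gromov and Guth. The description of codimension-two cycles as singularities of circle-valued maps is that of \cite{ABO}. Filling a manifold with balls and using the exact count in each of them is how M.~Hutchings bounds ECH capacities from below by the volume \cite{Hutchings}. The comparison between jets and Monge--Amp\`ere masses goes back to J.-P.~Demailly \cite{Demailly93}, and the duality between positive currents and positive forms to \cite{Sullivan,HL83}.

We should also say what is not proved. The constant $c$ in Theorem \ref{thm:CPn} comes from a compactness argument and is not explicit. We do not compute the widths beyond the threshold. Nor do we decide whether the constant in Corollary \ref{cor:weyl} can be lowered by sweepouts that are far from calibrated. For general transcendental classes we prove only $\tau\leq\vol$; see Remark \ref{rem:tori}.

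\subsection{Structure of the paper}

Section \ref{sec:review} collects the facts on cycles and currents that we use. In Section \ref{sec:index} we construct $\lambda$, compute it on linear systems, and prove the local estimate. Theorem \ref{thm:MA} and Corollary \ref{cor:weyl} are proved in Section \ref{sec:MA}, Theorems \ref{thm:CPn} and \ref{thm:volume} in Section \ref{sec:kahler}, and Theorem \ref{thm:integrable} in Section \ref{sec:nonint}. Two standard lemmas on positive currents are proved in the appendix.

\section{A short review of cycles and positive currents}\label{sec:review}

\subsection{Cycles and their excess}

We regard currents of dimension $2n-2$ as $2$-forms with distributional coefficients, so that $T(\psi)=\int T\wedge\psi$. A cycle on an oriented $2n$-manifold $U$, which need not be closed, is a locally integer rectifiable current of this dimension without boundary in $U$. By the Federer--Fleming theorem, the cycles with a given bound on their mass form a compact metrizable space in the weak topology \cite[\S27]{Simon}. A \emph{compact family} is a closed subset of such a space.

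A \emph{Hermitian form} is a smooth strictly positive $(1,1)$-form $\theta$, not necessarily closed. It defines a metric, and hence a mass measure $\|T\|_\theta$. We put $\psi_\theta:=\theta^{n-1}/(n-1)!$. Wirtinger's inequality says that $\psi_\theta\leq1$ on oriented unit $(2n-2)$-planes, with equality exactly on the complex hyperplanes with their complex orientation. Therefore the \emph{excess}
\[
e^\theta_T:=\|T\|_\theta-T\wedge\psi_\theta
\]
is a nonnegative measure. On $X$ we have $e_T^\omega(X)=\M(T)-\cb([T])$, which proves \eqref{eq:calibration}. For an open set $O$, both $\|T\|_\theta(O)$ and $e_T^\theta(O)$ are lower semicontinuous in $T$, as one sees by integrating against cutoff functions supported in $O$.

On $\C^n$ we use $\omega_0=\frac i2\sum dz_j\wedge d\bar z_j$, and write $\|T\|_0$ and $e^0_T$ for the corresponding measures. If $B_r$ is the open ball of radius $r$ about the origin, then $\int_{B_r}\omega_0^n=(\pi r^2)^n$. We set $\kappa:=\pi^{n-1}/(n-1)!$.

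\begin{theorem}[King \cite{King}; Lelong, see {\cite[Ch.~III]{Demailly}}]\label{thm:king}
A cycle with zero excess on a complex manifold is an effective divisor. If an effective divisor $T$ on $B_1$ has multiplicity $m$ at the origin, then $\|T\|_0(B_1)\geq m\kappa$.
\end{theorem}

\subsection{Positive currents}

A current $S$ is \emph{positive of type $(1,1)$} if $S(\psi)\geq0$ for every real test form $\psi$ that is nonnegative on complex hyperplanes. In a local frame of $(1,0)$-forms, $S$ is then given by a semipositive Hermitian matrix of measures, and its mass is controlled by $S\wedge\psi_\omega$. Since $\int_XS\wedge\psi_\omega=\cb(a)$ for $S\in\cC(a)$, the convex set $\cC(a)$ is weakly compact.

\begin{lemma}\label{lem:limit}
Let $T_j$ be cycles on $X$, and let $k_j\to\infty$ be such that $[T_j]/k_j\to a$ and $\M(T_j)/k_j\to\cb(a)$. Then a subsequence of $T_j/k_j$ converges to some $S\in\cC(a)$. Along it, for every Hermitian form $\theta$,
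\[
\frac{e^\theta_{T_j}(X)}{k_j}\to0,\qquad\frac{\|T_j\|_\theta}{k_j}\to S\wedge\psi_\theta\quad\text{weakly}.
\]
\end{lemma}

\begin{proof}
The masses of $T_j/k_j$ are bounded, so a subsequence converges to a closed current $S$ in the class $a$. By assumption $e^\omega_{T_j}(X)=o(k_j)$. Let $\Phi$ be a continuous function on the bundle of oriented unit $(2n-2)$-planes which is nonnegative on complex hyperplanes. This bundle is compact, so for every $\ve>0$ there is $C_\ve$ with $\Phi\geq-\ve-C_\ve(1-\psi_\omega)$. It follows that
\[
\liminf_{j\to\infty}\frac1{k_j}\int\Phi(\vec T_j)\,d\|T_j\|_\omega\geq0.
\]
Taking for $\Phi$ a test form shows that $S$ is positive of type $(1,1)$. Taking $\Phi(\xi)=\psi_\theta(\xi)-|\xi|_\theta$ gives the first limit, and the second follows from it.
\end{proof}

On a complex manifold we normalize $d^c=\frac1{2\pi i}(\partial-\bar\partial)$. Thus $dd^c\log|f|$ is the divisor of a holomorphic function $f$, and $d^c\log|f|=\frac1{2\pi}d\arg f$. We use the following properties of plurisubharmonic functions $v\not\equiv-\infty$ on a domain \cite[Ch.~1]{GZ}.
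\begin{itemize}
\item The topologies of distributions, of $W^{1,1}_{\rm loc}$, and of $L^q_{\rm loc}$ for $1\leq q<\infty$ coincide on them.
\item A convergent sequence is locally uniformly bounded above. A sequence which is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a convergent subsequence.
\end{itemize}

\begin{theorem}[Boucksom \cite{Boucksom}]\label{thm:boucksom}
On a compact K\"ahler manifold, define
\[
\vol(a):=\sup_{S\in\cC(a)}\int_XS_\ac^n,
\]
with value zero if $\cC(a)$ is empty. This function is finite, homogeneous of degree $n$, and continuous on $H^{1,1}(X,\R)$. For every holomorphic line bundle, $\vol(c_1(L))=\vol(L)$.
\end{theorem}

If $\vol(L)>0$, then $X$ is projective and the upper limit defining $\vol(L)$ is a limit \cite[Example 11.4.7]{Lazarsfeld}.

\section{Circle-valued maps and the size of a family}\label{sec:index}

\subsection{The sweepout class}

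A divisor determines the phase $f/|f|$ of a defining function, up to a choice of gauge. Arbitrary cycles have phases as well, and the ambiguity of a constant factor produces the class $\lambda$.

Let $K$ be a compact family of cycles on a connected oriented manifold $U$. By a \emph{coordinate ball} we mean a Euclidean ball $D$ which is relatively compact in an oriented chart of $U$. A \emph{family of primitives} on $D$ is a continuous map $T\mapsto\beta_T$ from $K$ to the real $1$-forms in $L^1(D)$, with $d\beta_T=T$ on $D$.

\begin{lemma}\label{lem:phase}
Families of primitives exist. Given one, for each $T\in K$ there is a map $u\in W^{1,1}(D,S^1)$, unique up to a constant factor, such that
\begin{equation}\label{eq:phase}
du=2\pi i\,u\,\beta_T.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function in the chart, equal to $1$ near $\overline D$. Let $G$ denote convolution with the fundamental solution of the Euclidean Hodge Laplacian. Then
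\[
\chi T=d\,d^*G(\chi T)+d^*G(d\chi\wedge T).
\]
The kernel of $d^*G$ is locally integrable, so $T\mapsto d^*G(\chi T)$ is continuous from $K$ to $L^1(D)$. The last term is smooth and closed near $\overline D$, and depends continuously on $T$ in the smooth topology there. Adding its radial primitive to $d^*G(\chi T)$ gives $\beta_T$.

By slicing and the isoperimetric inequality, $T=dF$ on $D$ for an integer rectifiable current $F$ of codimension one and finite mass. The closed $1$-form $\beta_T-F$ has measure coefficients, so it equals $d\vartheta$ for some $\vartheta\in BV(D)$. The derivative of $\vartheta$ has absolutely continuous part $\beta_T$ and no Cantor part, and the jumps of $\vartheta$ are integers. By the chain rule in $BV$ \cite[Theorem 3.96]{AFP}, the map $u=e^{2\pi i\vartheta}$ satisfies \eqref{eq:phase}. If $u'$ is another solution, then $d(u'\bar u)=0$.
\end{proof}

Let $E\subset K\times L^1(D)$ be the set of pairs $(T,u)$ satisfying \eqref{eq:phase}. It is compact, because the maps $u$ are bounded in $W^{1,1}(D)$ and \eqref{eq:phase} passes to the limit. The circle acts freely on $E$ with quotient $K$, and the normalization $\int_Du\,\bar u_0>0$ defines a section near any point $(T_0,u_0)$. So $E\to K$ is a principal circle bundle.

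Its isomorphism class does not depend on the choices. Indeed, let $\beta'_T$ be a family of primitives on a coordinate ball $D'\subset D$. Then $\beta'_T-\beta_T=dh_T$ on $D'$, where $h_T\in W^{1,1}(D')$ has mean zero and depends continuously on $T$ by Poincar\'e's inequality. The map $u\mapsto e^{2\pi ih_T}u|_{D'}$ identifies the two bundles. Any two coordinate balls of $U$ are joined by a chain of overlapping ones.

\begin{definition}[The sweepout class and the index]
The class $\lambda\in H^2(K,\Z)$ is the Euler class of $E$ in \v Cech cohomology. Following E.~Fadell and P.~Rabinowitz \cite{FR}, we set
\[
\ind K:=\min\{N\geq0\mid\lambda^N=0\text{ on }K\}.
\]
\end{definition}

With this notation, $w_p(\alpha)$ is the infimum of the masses $M$ for which $\ind\cZ(\alpha,M)>p$.

\begin{lemma}\label{lem:index}
The index has the following properties.
\begin{enumerate}
\item It does not increase on passing to a subfamily, and does not change on adding a fixed cycle.
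\item If $O\subset U$ is open and connected, and $K|_O$ is the family of restrictions, then $\ind K\leq\ind K|_O$.
\item If $K=K_1\cup\dots\cup K_l$ with each $K_i$ closed, then $\ind K\leq\sum_i\ind K_i$.
\item If $K_1\supset K_2\supset\cdots$ are compact families, then $\ind K_i=\ind\bigcap_lK_l$ for large $i$.
\item If there is an equivariant continuous map $E\to\C^N\setminus\{0\}$, then $\ind K\leq N$. If there is one $S^{2N-1}\to E$, then $\ind K\geq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle of a subfamily is the restriction of $E$. Multiplication by a phase of a fixed cycle $T_0$ identifies the bundles of $K$ and $K+T_0$. Choosing $D$ in $O$ shows that $E$ is pulled back from $K|_O$. This proves (1) and (2).

Property (4) is the continuity of \v Cech cohomology. It implies that a power of $\lambda$ which vanishes on $K_i$ vanishes on a neighborhood of $K_i$, and (3) follows by taking relative cup products. Finally, the maps in (5) induce maps to and from $\CP^{N-1}$ which match $E$ with the Hopf bundle.
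\end{proof}

\begin{remark}
The proofs use nothing from Almgren's theory, but the widths are the usual ones. On $X$, let $G$ be the Green operator and take $\beta_T=d^*GT+\eta$, where $\eta$ is a primitive on $D$ of the harmonic form in the class $[T]$. If $T-T_0=dF$ with $F$ integral, a phase of $T$ is obtained from a phase of $T_0$ by a factor $e^{2\pi i\vartheta}$ with $\|\vartheta\|_{L^1}\leq C\M(F)$. Thus $E$ extends to the whole space of cycles with the flat topology. For $X=\CP^n$, each component of this space is a $K(\Z,2)$ by \cite{Almgren}, and the next proposition shows that $\lambda$ generates its second cohomology group.
\end{remark}

\subsection{The index of a linear system}

\begin{proposition}\label{prop:linear}
Let $L$ be a holomorphic line bundle on a compact connected complex manifold. The complete linear system $|L|$ is a compact family of index $h^0(L)$.
\end{proposition}

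\begin{proof}
Put $N=h^0(L)$, and assume $N\geq1$. If nonzero sections $s_j$ converge to $s\neq0$, then in a local trivialization $\log|s_j|\to\log|s|$ almost everywhere, and hence in $W^{1,1}_{\rm loc}$. So the divisor $Z(s)$ depends continuously on $[s]$, and $|L|$ is homeomorphic to $\CP^{N-1}$. This gives $\ind|L|\leq N$.

On a coordinate ball where $L$ is trivialized, the forms $d^c\log|s|$ are a family of primitives. The map $s/|s|$ solves \eqref{eq:phase}, as one checks by approximating it with $s/(|s|^2+\ve)^{1/2}$. Therefore $s\mapsto(Z(s),s/|s|)$ is an equivariant continuous map from the unit sphere of $H^0(L)$ to $E$, and $\ind|L|\geq N$.
\end{proof}

\subsection{The index of almost holomorphic cycles in a ball}

The next estimate is the topological substitute for counting jets.

\begin{proposition}\label{prop:local}
For every integer $m\geq1$ there is $\Lambda(n,m)>0$ such that, for all $\Lambda\geq\Lambda(n,m)$ and $r>0$, the family of cycles $T$ on $B_r$ satisfying
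\begin{equation}\label{eq:small}
\|T\|_0(B_r)+\Lambda\,e^0_T(B_r)\leq m\,\kappa\,r^{2n-2}
\end{equation}
has index at most $\binom{m+n}n$.
\end{proposition}

\begin{proof}
By scaling we may take $r=1$. The left-hand side of \eqref{eq:small} is lower semicontinuous, so these families are compact, and they decrease as $\Lambda$ grows. By Theorem \ref{thm:king}, their intersection $H$ consists of effective divisors of multiplicity at most $m$ at the origin. In view of Lemma \ref{lem:index}(4), it suffices to bound $\ind H$.

Lemma \ref{lem:potential} provides plurisubharmonic functions $v_T$ on $B_{3/4}$, depending continuously on $T\in H$, with $dd^cv_T=T$. We use the primitives $\beta_T=d^cv_T$ on $D=B_{1/2}$. On a ball, a divisor has a defining function, and a pluriharmonic function is the real part of a holomorphic one. Hence $v_T=\log|f_T|$ for a holomorphic function $f_T$ with divisor $T$. The solutions of \eqref{eq:phase} are the unimodular multiples of $f_T/|f_T|$. Consequently, for every $(T,u)\in E$, the function
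\[
f_{T,u}:=e^{v_T}u
\]
is holomorphic on $D$, with divisor $T$.

The map $(T,u)\mapsto f_{T,u}$ is equivariant. It is also continuous for locally uniform convergence. Indeed, if $(T_j,u_j)\to(T,u)$, then the $v_{T_j}$ are uniformly bounded above on $D$, so the $f_{T_j,u_j}$ form a normal family. Every subsequence has a further subsequence which converges to $f_{T,u}$ almost everywhere, and this identifies the limit.

Since $T$ has multiplicity at most $m$ at the origin, the Taylor polynomial of degree $m$ of $f_{T,u}$ is nonzero. We have obtained an equivariant continuous map $E\to\C^{\binom{m+n}n}\setminus\{0\}$, and Lemma \ref{lem:index}(5) applies.
\end{proof}

\section{Ball packings and Monge--Amp\`ere inequalities}\label{sec:MA}

\subsection{A lower bound for the trace}

We first work with one Hermitian form at a time.

\begin{proposition}\label{prop:trace}
Let $\theta$ be a Hermitian form on $X$ with $\int_X\theta^n<\tau(a)$, and let $f\geq0$ be continuous. Then there is $S\in\cC(a)$ such that
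\[
\int_Xf\,S\wedge\theta^{n-1}\geq\int_Xf\,\theta^n.
\]
\end{proposition}

\begin{proof}
Choose $t>\int_X\theta^n$ attained at $a$, with sequences $k_j,\alpha_j,p_j$ as in Definition \ref{def:tau}. The families
\[
K_j:=\cZ(\alpha_j,\,w_{p_j}(\alpha_j)+1)
\]
have index greater than $p_j$. Fix $\ve\in(0,1)$ so small that $(1+\ve)^2\int_X\theta^n<t$.

\smallskip
{\bf Step 1: the model packing.}
By Vitali's theorem there are finitely many disjoint open balls in the unit cube of $\R^{2n}$, of radii $\rho_1,\dots,\rho_q$, whose total Lebesgue measure exceeds $1-\ve$. Choose $R$ so large that the integers $m_i:=\lceil\pi R^2\rho_i^2\rceil$ satisfy
\begin{equation}\label{eq:count}
\binom{m_i+n}n\leq(1+\ve)\frac{(\pi R^2\rho_i^2)^n}{n!},\qquad i=1,\dots,q.
\end{equation}
Set $\Lambda:=\max_i\Lambda(n,m_i)$. None of these choices depends on $j$.

\smallskip
{\bf Step 2: transferring the packing to $X$.}
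Every point of $X$ is the center of a chart in which $J$ and $\theta$ are standard at that point. On a small enough ball of this chart,
\begin{equation}\label{eq:volumes}
(1+\ve)^{-1}\theta^n\leq\omega_0^n\leq(1+\ve)\theta^n,
\end{equation}
and every cycle satisfies
\begin{equation}\label{eq:compare}
\|T\|_0+\Lambda e^0_T\leq(1+\ve)\|T\|_\theta+\Lambda e^\theta_T.
\end{equation}
In fact, \eqref{eq:compare} compares two continuous functions of the oriented tangent plane, and the inequality between them is strict at the center. Cover $X$ by finitely many such balls, and remove from each the closures of the previous ones. This gives disjoint open sets $U_l$, each with its chart, whose union has full measure.

In the chart of $U_l$, consider the grid of cubes of side $Rk_j^{-1/2}$. In each cube contained in $U_l$, place a rescaled copy of the model packing. Let $\mathcal B_j$ be the resulting collection of disjoint balls. If $b\in\mathcal B_j$ is a copy of the $i$-th model ball, we write $m_b=m_i$ and denote its radius by $r_b$, so that
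\begin{equation}\label{eq:radius}
\pi R^2\rho_i^2=k_j\pi r_b^2,\qquad(\pi r_b^2)^n=\int_b\omega_0^n.
\end{equation}
The cubes exhaust the sets $U_l$ as $j\to\infty$. So \eqref{eq:volumes} gives
\begin{equation}\label{eq:uncovered}
\limsup_{j\to\infty}\int_{X\setminus\bigcup\mathcal B_j}\theta^n\leq4\ve\int_X\theta^n.
\end{equation}

\smallskip
{\bf Step 3: a cycle which is large in every ball.}
For $b\in\mathcal B_j$, let $K_b\subset K_j$ be the closed set of cycles such that
\[
\|T\|_0(b)+\Lambda e^0_T(b)\leq m_b\,\kappa\,r_b^{2n-2}.
\]
Proposition \ref{prop:local} and Lemma \ref{lem:index}(1),(2) give $\ind K_b\leq\binom{m_b+n}n$. By \eqref{eq:count}, \eqref{eq:radius} and \eqref{eq:volumes},
\[
\sum_{b\in\mathcal B_j}\ind K_b\leq(1+\ve)\frac{k_j^n}{n!}\sum_{b\in\mathcal B_j}\int_b\omega_0^n\leq(1+\ve)^2\frac{k_j^n}{n!}\int_X\theta^n.
\]
For large $j$ this is smaller than $p_j$. By Lemma \ref{lem:index}(3), the sets $K_b$ do not cover $K_j$. Choose $T_j\in K_j$ outside all of them. Since $m_b\geq k_j\pi r_b^2$, we have
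\[
m_b\,\kappa\,r_b^{2n-2}\geq\frac{k_j}{(n-1)!}\int_b\omega_0^n.
\]
Together with \eqref{eq:volumes} and \eqref{eq:compare}, this shows that
\begin{equation}\label{eq:large}
(1+\ve)\|T_j\|_\theta(b)+\Lambda e^\theta_{T_j}(b)\geq\frac{k_j}{(1+\ve)(n-1)!}\int_b\theta^n\qquad\text{for all }b\in\mathcal B_j.
\end{equation}

\smallskip
{\bf Step 4: passing to the limit.}
We have $\cb(\alpha_j)\leq\M(T_j)\leq w_{p_j}(\alpha_j)+1$, so Lemma \ref{lem:limit} applies. Let $S_\ve\in\cC(a)$ be a limit of $T_j/k_j$. Multiply \eqref{eq:large} by $\inf_bf$, sum over $b$, and divide by $k_j$. The total contribution of the excess tends to zero, because $\Lambda$ is fixed. The radii tend to zero and $f$ is uniformly continuous, so \eqref{eq:uncovered} yields
\[
(1+\ve)^2\int_Xf\,S_\ve\wedge\theta^{n-1}\geq\int_Xf\,\theta^n-4\ve\max_Xf\int_X\theta^n.
\]
We conclude by letting $\ve\to0$ and using the compactness of $\cC(a)$.
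\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
Apply Proposition \ref{prop:trace} with $f=1$ and with $\theta$ a constant multiple of $\omega$. Since $\int_X\omega^n=n!\,V$, whenever $\tau(a)>0$ we get
\begin{equation}\label{eq:taubound}
(n-1)!\,\cb(a)\geq\tau(a)^{\frac1n}(n!\,V)^{\frac{n-1}n}.
\end{equation}
In particular $\tau(a)$ is finite.

Now put $k_j=p_j^{1/n}$. It is enough to consider a subsequence along which $w_{p_j}(\alpha_j)/k_j$ has a finite limit. The mass of a cycle bounds its class, so we may assume that $\alpha_j/k_j\to a$. The limit is then $\cb(a)$, and $\tau(a)\geq n!$. By \eqref{eq:taubound}, $\cb(a)\geq nV^{(n-1)/n}$.

If $X$ is K\"ahler and $[\omega]$ is integral, then $[\omega]=c_1(L)$ for an ample bundle $L$. The system $|kL|$ has index $h^0(kL)\sim k^nV$ and consists of cycles of mass $knV$. So the constant is attained.
\end{proof}

\subsection{From traces to the determinant}

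We use the arithmetic--geometric mean inequality in the following pointwise form. If $\gamma$ is a semipositive $(1,1)$-form and $\mu$ a positive volume form, then
\begin{equation}\label{eq:amgm}
\inf\{\gamma\wedge\theta^{n-1}\mid\theta>0,\ \theta^n=\mu\}=(\gamma^n/\mu)^{1/n}\,\mu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:MA}]
Let $\mathcal P$ be the convex cone of smooth strictly positive $(n-1,n-1)$-forms. By taking an $(n-1)$-st root \cite{Michelsohn}, each $\Psi\in\mathcal P$ can be written uniquely as $f\theta^{n-1}$, where $f>0$ is smooth and $\theta$ is a Hermitian form with $\theta^n=\mu$. Put $h(\Psi):=\int_Xf\mu$. By \eqref{eq:amgm},
\[
h(\Psi)=\min\Big\{\int_X\gamma\wedge\Psi\ \Big|\ \gamma\text{ Hermitian},\ \gamma^n=\mu\Big\},
\]
the minimum being attained at $\gamma=\theta$. So $h$ is concave.

The function
\[
(S,\Psi)\mapsto\int_XS\wedge\Psi-h(\Psi)
\]
is continuous and affine in $S$ on the compact convex set $\cC(a)$, and convex in $\Psi$. By Proposition \ref{prop:trace}, $\cC(a)$ is nonempty and the maximum over $S$ is nonnegative for every $\Psi$. Ky Fan's minimax theorem \cite{Fan} allows us to exchange the maximum over $S$ with the infimum over $\Psi$. We obtain a single $S\in\cC(a)$ for which the function is nonnegative on all of $\mathcal P$. As $f$ is arbitrary, this means that
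\[
S\wedge\theta^{n-1}\geq\mu\qquad\text{for every Hermitian form $\theta$ with }\theta^n=\mu.
\]
These inequalities between measures pass to absolutely continuous parts. Applying them to a countable uniformly dense set of such forms $\theta$, and using \eqref{eq:amgm} with $\gamma=S_\ac$, we get $S_\ac^n\geq\mu$ almost everywhere.
\end{proof}

\section{The K\"ahler case and the volume of a line bundle}\label{sec:kahler}

Divisors have zero excess, so Proposition \ref{prop:linear} and \eqref{eq:calibration} give
\begin{equation}\label{eq:exact}
w_p(c_1(L))=\cb(c_1(L))\qquad\text{for }0\leq p<h^0(L).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Suppose that $\tau(a)>0$, and let $\mu$ be a volume form of total mass less than $\tau(a)$. Theorems \ref{thm:MA} and \ref{thm:boucksom} give $\int_X\mu\leq\vol(a)$. Hence $\tau(a)\leq\vol(a)$.

Next, let $a$ be a real combination of first Chern classes of holomorphic line bundles, with $\vol(a)>0$. Write $a=\lim_jc_1(L_j)/l_j$ with positive integers $l_j$. By continuity, $\vol(L_j)/l_j^n\to\vol(a)$. Choose integers $s_j\geq j$ with
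\[
\frac{n!\,h^0(s_jL_j)}{s_j^n}\geq\Big(1-\frac1j\Big)\vol(L_j).
\]
By \eqref{eq:exact}, the sequences $k_j=s_jl_j$, $\alpha_j=s_jc_1(L_j)$ and $p_j=h^0(s_jL_j)-1$ show that $\vol(a)$ is attained at $a$. So $\tau(a)=\vol(a)$.

Finally, let $a=c_1(L)$ and $n!\,p_k/k^n\to t$. If $w_{p_k}(ka)/k$ tends to $\cb(a)$ along a subsequence, then $t\leq\tau(a)=\vol(L)$. In view of \eqref{eq:calibration}, this proves the assertion for $t>\vol(L)$.

Suppose that $0<t\leq\vol(L)$. Fix $\ve>0$ and put $l=\lceil\ve k\rceil$. For large $k$ there is a divisor $D_0\in|lL|$, and $h^0((k+l)L)>p_k$. The family $|(k+l)L|-D_0$ lies in the class $ka$ and has index greater than $p_k$, by Lemma \ref{lem:index}(1). Its members have mass at most $(k+2l)\,\cb(a)$. Therefore
\[
\limsup_{k\to\infty}\frac{w_{p_k}(ka)}k\leq(1+2\ve)\,\cb(a),
\]
and we let $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CPn}]
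The first assertion is \eqref{eq:exact}. Let $a$ be the hyperplane class, so that $\cb(a)=\vol(\CP^{n-1})$ and $\vol(a)=1$. If the second assertion fails, there are $d_j\geq1$ and $p_j\geq(1+\delta)\binom{n+d_j}n$ with $w_{p_j}(d_j)/d_j\to\cb(a)$.

If $d_j\to\infty$ along a subsequence, then $\tau(a)\geq1+\delta$, contradicting Theorem \ref{thm:volume}. Otherwise we may assume that $d_j=d$ is constant. Then $\ind\cZ(da,M)>\binom{n+d}n$ for every $M>d\,\cb(a)$. By Theorem \ref{thm:king}, the intersection of these families is $|\mathcal O(d)|$, which has index $\binom{n+d}n$. This contradicts Lemma \ref{lem:index}(4).
\end{proof}

\begin{remark}\label{rem:tori}
The equality $\tau=\vol$ does not require the existence of divisors. Let $X$ be a complex torus and let $a$ be a K\"ahler class, represented by a constant form. Approximate this form by rational constant symplectic forms $a_i$, and choose constant complex structures $J_i\to J$ compatible with them. Each $(X,J_i)$ is an abelian variety, and for divisible $k$ the class $ka_i$ contains a linear system of index $k^n\int_Xa_i^n/n!$. The tangent spaces of its members are uniformly close to $J$-complex hyperplanes, so their mass is $(1+o(1))k\,\cb(a)$ as $i\to\infty$. Hence $\tau(a)=\int_Xa^n=\vol(a)$. We do not know whether equality holds for all classes on every compact K\"ahler manifold.
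\end{remark}

\section{The Nijenhuis tensor as an obstruction}\label{sec:nonint}

In this section $n\geq3$. Theorem \ref{thm:MA} allows us to concentrate a fixed amount of Monge--Amp\`ere mass in a very thin polydisc. On a complex manifold this is achieved by currents which are large mainly in the thin direction. We show that the Nijenhuis tensor rules out such currents, if the thin direction is chosen well.

Write $z=(z_1,z')\in\C\times\C^{n-1}$ and
\[
P_{\delta,r}:=\{|z_1|\leq\delta r,\ |z'|\leq r\}.
\]
In a chart where $J$ is standard at the origin, the $(1,0)$-parts $\xi_j$ of the forms $dz_j$ are a local frame. For a positive current $S=\frac i2\sum S_{j\bar l}\,\xi_j\wedge\bar\xi_l$, we put
\[
\tr'S:=S_{2\bar2}+\dots+S_{n\bar n}.
\]

\begin{lemma}\label{lem:nijenhuis}
If $J$ is not integrable, there are a Darboux chart, with $J$ standard at the origin, and a constant $A$, such that every closed positive $(1,1)$-current satisfies
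\[
S_{1\bar1}\leq A\,\tr'S
\]
on a fixed neighborhood of the origin.
\end{lemma}

\begin{proof}
For a $(1,0)$-form $\xi$, let $N\xi$ be the $(0,2)$-part of $d\xi$. The map $N$ is a tensor, and by the Newlander--Nirenberg theorem it is nonzero at some point $x$.

We claim that $N\xi\wedge\bar\xi\neq0$ for some covector $\xi$ at $x$. Otherwise the sesquilinear map $(\xi,\eta)\mapsto N\xi\wedge\bar\eta$ would vanish identically, by polarization. Since $n\geq3$, this would force $N=0$ at $x$. After a unitary change of coordinates, we obtain a Darboux chart centered at $x$ with $N\xi_1\wedge\bar\xi_1\neq0$ near the origin.

The $(0,3)$-part of the equation $dS=0$ contains no derivatives of the coefficients. It reads
\[
\sum_{j,l}S_{j\bar l}\,N\xi_j\wedge\bar\xi_l=0.
\]
Let $(s_{j\bar l})$ be the semipositive matrix of densities of the $S_{j\bar l}$ with respect to $\sum_jS_{j\bar j}$, and put $s'=\sum_{j\geq2}s_{j\bar j}$. Using $|s_{j\bar l}|^2\leq s_{j\bar j}s_{l\bar l}$, we find near the origin that
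\[
s_{1\bar1}\leq C\sum_{(j,l)\neq(1,1)}|s_{j\bar l}|\leq C'\big(\sqrt{s_{1\bar1}s'}+s'\big).
\]
This implies $s_{1\bar1}\leq As'$, with $A$ depending only on $C'$.
\end{proof}

The other directions, however, cannot carry much mass in a thin polydisc.

\begin{lemma}\label{lem:thin}
For all $M>0$ and $1<q<\infty$ there is $C>0$ with the following property. If $S$ is a closed positive $(1,1)$-current of mass at most $M$ on $B_4\subset\C^n$, for the standard complex structure, then
\[
\tr'S(P_{\delta,1})\leq C\,\delta^{2-2/q}\qquad\text{for }0<\delta\leq\tfrac12.
\]
\end{lemma}

\begin{proof}
These currents form a compact set. By Lemma \ref{lem:potential}, we can write $S=dd^cv$ on $B_3$ with $\|v\|_{L^q(B_{5/2})}\leq C$. The measure $\tr'S$ is a constant multiple of $\Delta'v$, where $\Delta'$ is the Laplacian in the variables $z'$.

Let $\chi\geq0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We test $\Delta'v$ against $\chi(|z_1|/\delta)\,\chi(|z'|)$. No derivative falls on the first factor, so H\"older's inequality gives
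\[
\tr'S(P_{\delta,1})\leq C\int_{P_{\delta,2}}|v|\leq C\,\|v\|_{L^q(B_{5/2})}\,\delta^{2(1-1/q)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integrable}]
Suppose that $J$ is not integrable and that $\tau(a)>0$. We work in the chart of Lemma \ref{lem:nijenhuis}. The positive constants $c$, $C$ and $M$ below depend neither on $\delta\in(0,\frac12]$ nor on the small number $r>0$.

\smallskip
{\bf Step 1: concentration.}
The volume of $P_{\delta,r}$ is a constant times $\delta^2r^{2n}$. So there is a smooth positive volume form $\mu$ on $X$, of total mass less than $\tau(a)$, with
\[
\mu\geq c\,\delta^{-2}r^{-2n}\,\omega^n\quad\text{on }P_{\delta,r}.
\]
Let $S^r\in\cC(a)$ be given by Theorem \ref{thm:MA}, and let $s$ be the coefficient matrix of $S^r_\ac$. By Hadamard's inequality and Lemma \ref{lem:nijenhuis}, almost everywhere on $P_{\delta,r}$,
\[
c\,\delta^{-2}r^{-2n}\leq\det s\leq s_{1\bar1}\cdots s_{n\bar n}\leq A\,(s_{2\bar2}+\dots+s_{n\bar n})^n.
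\]
Taking $n$-th roots and integrating, we get
\begin{equation}\label{eq:concentration}
\tr'S^r(P_{\delta,r})\geq c\,\delta^{2-2/n}\,r^{2n-2}.
\end{equation}

\smallskip
{\bf Step 2: blow-up.}
Fix $\delta$ and push $S^r$ forward by the dilation $z\mapsto z/r$. By Lemma \ref{lem:monotone}, the resulting currents have mass at most $M$ on $B_4$. Along a sequence $r\to0$ they converge to a closed current $S$ of mass at most $M$. The rescaled almost complex structures and frames converge uniformly to the standard ones. Therefore $S$ is positive of type $(1,1)$ for the standard structure, and the rescaled measures $\tr'S^r$ converge weakly to $\tr'S$. As $P_{\delta,1}$ is compact, \eqref{eq:concentration} gives
\[
\tr'S(P_{\delta,1})\geq c\,\delta^{2-2/n}.
\]
On the other hand, Lemma \ref{lem:thin} with $q=2n$ bounds the left-hand side by $C\delta^{2-1/n}$. For small $\delta$ this is a contradiction. So $\tau(a)=0$.

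\smallskip
For the last assertion, suppose first that the stated limit holds. Then $\tau([\omega])\geq t>0$, so $J$ is integrable. Conversely, if $J$ is integrable, then $[\omega]=c_1(L)$ for an ample line bundle with $\vol(L)=\int_X\omega^n$, and Theorem \ref{thm:volume} applies.
\end{proof}

\begin{remark}
When $n=2$ there are no $(0,3)$-forms, and the constraint of Lemma \ref{lem:nijenhuis} disappears. Theorem \ref{thm:MA} and Corollary \ref{cor:weyl} hold in this dimension, but we make no claim about integrability.
\end{remark}

\appendix
\section{Two facts on closed positive currents}

\subsection{Continuous local potentials}

\begin{lemma}\label{lem:potential}
Let $0<\rho<\rho'$, and let $K$ be a weakly compact set of closed positive $(1,1)$-currents of bounded mass on $B_{\rho'}\subset\C^n$. There are plurisubharmonic functions $v_S$ on $B_\rho$, for $S\in K$, such that $dd^cv_S=S$ and $S\mapsto v_S$ is continuous in $W^{1,1}_{\rm loc}$ and in $L^q_{\rm loc}$ for every $q<\infty$.
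\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function in $B_{\rho'}$, equal to $1$ on a ball $B$ containing $\overline{B_\rho}$. Convolution with the Newtonian kernel gives a function $v^0_S$, continuous in $S$ as a distribution, with
\[
dd^cv_S^0\wedge\omega_0^{n-1}=\chi\,S\wedge\omega_0^{n-1}.
\]
On $B$, the current $R_S:=S-dd^cv_S^0$ is closed, real, primitive and of type $(1,1)$. Hence $*R_S=-R_S\wedge\omega_0^{n-2}/(n-2)!$ is closed too, and the coefficients of $R_S$ are harmonic. In particular $R_S$ is smooth, and depends continuously on $S$ in the smooth topology.

Let $\gamma_S$ be the radial primitive of $R_S$. Its $(0,1)$-part is $\bar\partial$-closed. Let $h_S$ be the solution of $\bar\partial h_S=\gamma_S^{0,1}$ of least norm in $L^2(B_\rho)$, which depends continuously on $S$ by H\"ormander's estimate. Then $R_S=2\pi\,dd^c\operatorname{Im}h_S$, and we take for $v_S$ the plurisubharmonic representative of $v_S^0+2\pi\operatorname{Im}h_S$. It is continuous in $S$ as a distribution, and therefore in the other topologies.
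\end{proof}

\subsection{Monotonicity}

The following is the usual monotonicity argument for calibrated currents \cite{HL82}.

\begin{lemma}\label{lem:monotone}
Fix $a\in H^2(X,\R)$ and a Darboux chart in which $J$ is standard at the origin. There are $C,r_0>0$ such that every $S\in\cC(a)$ has mass at most $Cr^{2n-2}$ in $B_r$, for all $r<r_0$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_\omega$ and $\sigma=S\wedge\psi$. Let $Y$ be the radial vector field of the chart, so that $d\,\iota_Y\psi=(2n-2)\psi$.

Let $H$ be a $J$-complex hyperplane, and let $Y^\top$ be the orthogonal projection of $Y$ onto $H$. The normal space of $H$ is also its symplectic complement. So on $H$,
\[
d|z|\wedge\iota_Y\psi=d|z|(Y^\top)\,\psi\leq(1+C|z|)\,|z|\,\psi,
\]
where we used that the metric is Euclidean up to $O(|z|)$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $W(r):=\int\chi(|z|/r)\,d\sigma$. Testing $dS=0$ against $\chi(|z|/r)\,\iota_Y\psi$ and using the positivity of $S$, we obtain
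\[
(2n-2)W(r)\leq(1+Cr)\int-\chi'\Big(\frac{|z|}r\Big)\frac{|z|}r\,d\sigma=(1+Cr)\,r\,W'(r).
\]
Hence $W(r)\big((1+Cr)/r\big)^{2n-2}$ is nondecreasing for small $r$. Since $\sigma(B_{r/2})\leq W(r)\leq\cb(a)$, the lemma follows.
\end{proof}

\end{document}
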